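\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Idm}{Idm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Classification of cubic forms with radial infinity-Laplacian]{Nilpotent frames and the classification\\ of cubic forms with radial infinity-Laplacian}
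\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 17A30; Secondary 35J94, 53C42, 17C40, 15A66}
\keywords{Nonassociative algebras, infinity-Laplacian, cubic minimal cones, Hsiang algebras, idempotents, Clifford systems}

\begin{abstract}
We determine all cubic forms $u$ on a Euclidean space for which $\Delta_\infty u$ is a constant multiple of $|x|^2u$. Up to isometry and scaling, there are two infinite families and sixteen sporadic forms. This solves the problem, posed by Hsiang in 1967, of classifying radial eigencubics: there are exactly thirteen exceptional ones. Fox and Tkachev recently proved that the nonzero idempotents of the algebra of $u$ form a compact analytic manifold. We identify this manifold in every case and determine when its components are orbits of the automorphism group, which answers one of their questions. The proof rests on a Peirce decomposition with respect to three $2$-nilpotents.
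\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Cubic forms and their algebras}
Let $u\neq0$ be a cubic form on the Euclidean space $\R^n$, and let $\Delta_\infty u=\ip{(\operatorname{Hess}u)\nabla u,\nabla u}$. The subject of this paper is the equation
\begin{equation}\label{eq:radial}
\Delta_\infty u=54\,\theta\,|x|^2u,\qquad\theta\in\R .
\end{equation}
Its harmonic solutions define minimal cones \cite{Hsiang67}, and some of them give rise to nonclassical solutions of fully nonlinear elliptic equations \cite{NTV14}.

As in \cite[Chapter~6]{NTV14} and \cite{FT26}, we attach to $u$ the commutative algebra $\A$ on $\R^n$ whose product is given by $\ip{xy,z}=\frac16d^3u(x,y,z)$. Then $u(x)=\ip{x,x^2}$, the operators $L(x):y\mapsto xy$ are self-adjoint, and \eqref{eq:radial} reads $\ip{x^2,x^3}=\theta|x|^2\ip{x,x^2}$. Fox and Tkachev \cite{FT26} call such algebras \emph{radial $\infty$-Hsiang}. Let $\Idm(\A)$ be the set of all $e\neq0$ with $e^2=e$. For such an $e$, the eigenvalues of $L(e)$ on $e^\perp$ are among $-1,-\frac12,\frac12$, and their multiplicities $(n_{-1},n_{-1/2},n_{1/2})$ are the \emph{Peirce numbers} of $e$.

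The first main theorem of \cite{FT26} states that $\Idm(\A)$ is a compact real analytic manifold, of dimension $n_{1/2}$ near $e$. It does not say which manifolds and which Peirce numbers occur. We settle this by solving \eqref{eq:radial} completely.

\subsection{The classification}
Two cubic forms are \emph{equivalent} if a linear isometry carries one to a nonzero multiple of the other. Throughout, $\K$ is one of $\R,\C,\mathbb H,\mathbb O$ and $d=\dim_\R\K$. The space $\Herm_r(\K)$ of Hermitian $r\times r$ matrices carries the norm $|X|^2=\tr X^2$, and $\Herm^0_r(\K)$ is its trace-free part. A complexification carries the induced Hermitian norm, and $\times$ is the cross product of $\operatorname{Im}\mathbb O=\R^7$.

\begin{definition}\label{def:clifford}
Let $Z,Y$ be nonzero Euclidean spaces, and let $z\mapsto A(z)$ be a linear map from $Z$ to the self-adjoint operators on $Y$ with $A(z)^2=|z|^2\id$. A cubic form equivalent to $\ip{A(z)y,y}$ on $Z\oplus Y$, and also its algebra, is said to be of \emph{Clifford type}.
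\end{definition}

We put $q=\dim Z-1$. If $q\geq1$, then $\tr A(z)=0$ and we write $\dim Y=2l$. If $q=0$, the eigenvalues $\pm1$ of $A(z_0)$, for a fixed unit vector $z_0\in Z$, may have arbitrary multiplicities $l_\pm$.

\begin{mtheorem}\label{mthm:A}
A nonzero cubic form on a Euclidean space satisfies \eqref{eq:radial} for some $\theta$ if and only if it is equivalent to one of the following:
\begin{itemize}
\item[(i)] a form of Clifford type;
\item[(ii)] the form $t^3-3t|y|^2$ on $\R\oplus\R^{n-1}$, $n\geq1$;
\item[(iii)] one of the sixteen forms in Table~\ref{tab:forms}.
\end{itemize}
The three classes are disjoint, and the sixteen forms are pairwise inequivalent.
\end{mtheorem}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lllll}
\hline
algebra & space & cubic form & dimension & harmonic\\
\hline
$\mathsf C(\K)$ & $\Herm_3^0(\K)$ & $\tr X^3$ & $5,8,14,26$ & yes\\
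$\mathsf D(\K)$ & $\Herm_3(\K)$ & $\det X$ & $6,9,15,27$ & no\\
$\mathsf T(\K)$, $\K\neq\mathbb O$ & $\Herm_4^0(\K)$ & $\frac13\tr X^3$ & $9,15,27$ & yes\\
$\mathsf D_\C(\K)$ & $\Herm_3(\K)\otimes_\R\C$ & $\re\det X$ & $12,18,30,54$ & yes\\
$\mathsf G$ & $(\operatorname{Im}\mathbb O)^3$ & $\ip{x_1\times x_2,x_3}$ & $21$ & yes\\
\hline
\end{tabular}
\medskip
\caption{The sporadic solutions of \eqref{eq:radial}.}\label{tab:forms}
\end{table}

All these forms are known. The content of the theorem is that there are no others.

\subsection{Hsiang's problem}
In \cite{Hsiang67}, Hsiang asked for the classification of the cubic forms satisfying
\begin{equation}\label{eq:hsiang}
|\nabla u|^2\Delta u-\Delta_\infty u=\lambda|x|^2u,\qquad\lambda\in\R .
\end{equation}
They are called \emph{radial eigencubics}. A nonzero radial eigencubic is \emph{exceptional} if it is neither the cube of a linear form nor of Clifford type.

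\begin{mtheorem}\label{mthm:B}
The nonzero cubic solutions of \eqref{eq:hsiang} are the cubes of linear forms, the forms of Clifford type with $\tr A(z)\equiv0$, and, up to equivalence, exactly thirteen exceptional eigencubics. These are $t^3-3ty^2$ on $\R^2$ and the twelve harmonic forms in Table~\ref{tab:forms}. There is one in each of the dimensions
\[
2,\ 5,\ 8,\ 9,\ 12,\ 14,\ 15,\ 18,\ 21,\ 26,\ 27,\ 30,\ 54 .
\]
\end{mtheorem}

\subsection{The idempotent manifolds}
Question~(3) in \cite[Section~9]{FT26} asks whether the automorphism group $\Aut(\A)$ is always transitive on each component of $\Idm(\A)$. The answer is negative, and we can list all exceptions.

\begin{mtheorem}\label{mthm:C}
Let $\A$ be a Euclidean radial $\infty$-Hsiang algebra with $\A\A\neq0$.
\begin{itemize}
\item[(i)] The manifold $\Idm(\A)$ and the Peirce numbers are given by one of the rows of Table~\ref{tab:idm}. In particular, $\Idm(\A)$ has at most four connected components.
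\item[(ii)] Unless $\A$ is of Clifford type with $q\geq4$, each component of $\Idm(\A)$ is an orbit of the identity component of $\Aut(\A)$.
\item[(iii)] Let $\A$ be of Clifford type with $q\geq4$. Then $\Aut(\A)$ is transitive on the connected manifold $\Idm(\A)$ if and only if either $q=4$ and $A(z_0)\cdots A(z_4)=\pm\id$ for an orthonormal basis $z_0,\dots,z_4$ of $Z$, or $(q,l)$ is one of $(5,8)$, $(6,8)$, $(7,8)$, $(8,8)$, $(9,16)$.
\end{itemize}
\end{mtheorem}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
algebra & $\Idm(\A)$ & $(n_{-1},n_{-1/2},n_{1/2})$\\
\hline
Clifford, $q=0$ & $S^{l_+-1}\sqcup S^{l_--1}$ & $(0,l_-+1,l_+-1)$, $(0,l_++1,l_--1)$\\
Clifford, $q\geq1$ & a connected $S^{l-1}$-bundle over $S^q$ & $(q,\,l-q+1,\,l+q-1)$\\
$t^3-3t|y|^2$ & point $\sqcup\ S^{n-2}$ & $(n-1,0,0)$, $(1,0,n-2)$\\
$\mathsf C(\K)$ & $\K P^2$ & $(d+1,0,2d)$\\
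$\mathsf D(\K)$ & point $\sqcup\ \K P^2$ & $(0,3d+2,0)$, $(0,d+2,2d)$\\
$\mathsf T(\K)$ & $\K P^3$ & $(0,3d+2,3d)$\\
$\mathsf D_\C(\K)$ & $\frac{SU(3)}{SO(3)}$, $SU(3)$, $\frac{SU(6)}{Sp(3)}$, $\frac{E_6}{F_4}$ \ ($d=1,2,4,8$) & $(1,3d+2,3d+2)$\\
$\mathsf G$ & $G_2/SU(2)$ & $(4,5,11)$\\
\hline
\end{tabular}
\medskip
\caption{The idempotent manifolds. Here $S^{-1}=\emptyset$, and the sphere bundle is \eqref{eq:bundle}.}\label{tab:idm}
\end{table}

The smallest algebra for which transitivity fails has $(q,l)=(4,8)$ and dimension $21$.

\subsection{Relation to earlier work}
The forms $\mathsf C(\K)$ are Cartan's isoparametric cubics \cite{Cartan39}, and $\mathsf T(\R)$, $\mathsf T(\C)$ are examples of Hsiang \cite{Hsiang67}. The eigencubics of Clifford type were constructed and classified by Tkachev \cite{Tk10c}. For the other harmonic examples see \cite{Tk10b,NTV14,FT24}. Two subclasses of radial $\infty$-Hsiang algebras, the pseudocomposition and the admissible cubic algebras, are treated in \cite{MO93,EO00}. A classification of the algebras having an idempotent with exactly three distinct eigenvalues is announced in \cite{FT26}.

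The structure theory for \eqref{eq:hsiang} is due to Tkachev \cite{Tk10b}, \cite[Chapter~6]{NTV14}; for earlier work of Peng and Xiao on the harmonic case, see the accounts in \cite{FT24,Cui26}. This theory bounds the dimension of an exceptional eigencubic by $72$ and leaves $24$ candidates for the pair $(n_{-1},n_{-1/2})$, listed in \cite[Table~1]{FT24}. It is reported in \cite{FT24} that an unpublished manuscript excludes several of them, and that existence and uniqueness are not settled in general. Undecided candidates are still mentioned in October 2026 in \cite[Theorem~D]{Tk26}. Theorem~\ref{mthm:B} shows that thirteen candidates occur, each for a single form, and that the remaining eleven do not.

Our main tool is modeled on the Peirce decomposition of a Jordan algebra relative to a Jordan frame, and Lemma~\ref{lem:caseA} adapts the classical coordinatization of cubic Jordan algebras by composition algebras \cite{FK94,SV00}. Tkachev has announced a ``tetrad decomposition'' as part of the program surveyed in \cite{Tk19}. The decomposition in Subsection~\ref{ssec:dec} may well overlap with it, and we claim no priority for that idea.

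Besides standard facts on composition algebras, Jordan algebras, Clifford modules and compact groups, we use two theorems of Tkachev. The second is needed only for Theorem~\ref{mthm:B}.

\begin{theorem}[\cite{Tk10a}]\label{thm:eiconal}
Up to isometry, the cubic forms with $|\nabla F|^2=9|x|^4$ are $t^3-3t|y|^2$ and the four Cartan cubics $\sqrt6\,\tr X^3$ on $\Herm_3^0(\K)$.
\end{theorem}

\begin{theorem}[\cite{Tk10b}, {\cite[Chapter~6]{NTV14}}]\label{thm:harmonic}
A cubic solution of \eqref{eq:hsiang} is harmonic or is the cube of a linear form.
\end{theorem}

\medskip\noindent\textbf{Principal notation.}
\begin{center}
\small
\begin{tabular}{p{0.22\textwidth}p{0.70\textwidth}}
\hline
$f$, $x^\#$, $\ip{x,y,z}$ & the normalized form, its gradient and its third differential; \eqref{eq:dict}\\
$N$, $E^\pm$ & the Peirce spaces of a $2$-nilpotent; \eqref{eq:nilpeirce}\\
$[\cdot,\cdot]$ & a weighted inner product on $N\oplus E$; \eqref{eq:bracket}\\
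$w_i$, $L_i$, $V_i^\pm$, $M_i$ & a frame, its operators and its Peirce spaces; Definition~\ref{def:frame}, Lemma~\ref{lem:dec}\\
$I_i$, $\Omega$, $\phi$ & the components of the product that involve the $M_i$; Subsection~\ref{ssec:mult}\\
\hline
\end{tabular}
\end{center}

\subsection{Organization}
In Section~\ref{sec:prelim} we verify the examples and dispose of the algebras without $2$-nilpotents. Section~\ref{sec:nil} studies a single $2$-nilpotent, and Section~\ref{sec:frames} a frame of three. Theorems~\ref{mthm:A} and \ref{mthm:B} are proved in Section~\ref{sec:full}, and Theorem~\ref{mthm:C} in Section~\ref{sec:idm}. Some consequences and open questions are gathered in Section~\ref{sec:final}.

\medskip\noindent\textbf{Conventions.}~
All spaces are real, finite-dimensional and Euclidean, and isomorphisms are isometric. A \emph{$2$-nilpotent} is an element $w$ with $w^2=0$. The letters $(i,j,k)$ always denote a permutation of $(1,2,3)$, and $\eps,\delta,\gamma$ are signs.

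\section{Algebraic preliminaries}\label{sec:prelim}

\subsection{The basic identities}
At a maximum point $x$ of $u$ on the unit sphere we have $x^2=u(x)x$ and $u(x)>0$, so \eqref{eq:radial} gives $\theta=u(x)^2>0$. After rescaling $u$ we may therefore assume, as we do from now on, that $\theta=\frac43$. Put
\begin{equation}\label{eq:dict}
f=\tfrac16u,\qquad x^\#=\tfrac12x^2=\nabla f(x),\qquad\ip{x,y,z}=\ip{xy,z}=d^3f(x,y,z).
\end{equation}
Then $\operatorname{Hess}f(x)=L(x)$, and \eqref{eq:radial} becomes $\Delta_\infty f=2|x|^2f$, that is,
\begin{equation}\label{eq:H}
\ip{x,x^\#,x^\#}=2|x|^2f(x).
\end{equation}
Unless stated otherwise, $\A$ denotes an algebra satisfying \eqref{eq:H} with $f\neq0$. Note that \eqref{eq:H} passes to subalgebras. The next lemma corresponds to \cite[Lemmas~2.1 and 2.2]{FT26}.

\begin{lemma}\label{lem:identities}
For all $x\in\A$,
\begin{equation}\label{eq:G}
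x(xx^\#)+x^{\#\#}=2f(x)\,x+|x|^2x^\# ,
\end{equation}
and on the orthogonal complement of $x$ and $x^\#$,
\begin{equation}\label{eq:G2}
L(x)^3+L(x)L(x^\#)+L(x^\#)L(x)+L(xx^\#)=|x|^2L(x)+2f(x)\id .
\end{equation}
If $e\in\Idm(\A)$, then $|e|^2=\frac34$ and the eigenvalues of $L(e)$ on $e^\perp$ lie in $\{-1,-\frac12,\frac12\}$.
\end{lemma}
\begin{proof}
The differential of $x\mapsto x^\#$ is $L(x)$. Taking the gradient of \eqref{eq:H} gives \eqref{eq:G}, and differentiating \eqref{eq:G} in a direction orthogonal to $x$ and $x^\#$ gives \eqref{eq:G2}. For $x=2e$ we have $x^\#=x$ and $f(x)=\frac13|x|^2$. So \eqref{eq:H} gives $|x|^2=3$, and \eqref{eq:G2} becomes $(L(x)+2)(L(x)^2-1)=0$.
\end{proof}

\subsection{Frames and examples}\label{ssec:examples}
The following notion describes a copy of the algebra of $x_1x_2x_3$ inside $\A$.

\begin{definition}\label{def:frame}
A \emph{frame} is an orthonormal triple $w_1,w_2,w_3\in\A$ with $w_i^2=0$ and $w_iw_j=w_k$. We denote its span by $W$, and put $L_i=L(w_i)$ and
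\[
V_i=\{v\in W^\perp:\ L_jv=L_kv=0\},\qquad V_i^\pm=\{v\in V_i:\ L_iv=\pm v\}.
\]
The frame is \emph{full} if $V_1,V_2,V_3$ are all nonzero.
\end{definition}

We now check that the forms in Theorem~\ref{mthm:A} are solutions, and exhibit full frames in the last four rows of Table~\ref{tab:forms}.

\begin{example}\label{ex:clifford}
Let $f=\frac12\ip{A(z)y,y}$ as in Definition~\ref{def:clifford}. Then $(z,y)^\#=(\mu(y),A(z)y)$, where $\ip{\mu(y),\zeta}=\frac12\ip{A(\zeta)y,y}$ for $\zeta\in Z$. Hence
\[
\Delta_\infty f=\ip{A(z)^3y,y}+2\ip{A(\mu(y))y,A(z)y}=2|z|^2f+2\ip{\mu(y),z}|y|^2=2|x|^2f .
\]
\end{example}

\begin{example}
If $|\nabla f|^2=\frac13|x|^4$, then $\Delta_\infty f=\frac12\ip{\nabla|\nabla f|^2,\nabla f}=2|x|^2f$. By Theorem~\ref{thm:eiconal}, this covers $t^3-3t|y|^2$ and $\mathsf C(\K)$.
\end{example}

\begin{example}\label{ex:det}
For $X\in\Herm_3(\K)$ with diagonal entries $x_1,x_2,x_3$ and off-diagonal entries $b_1=X_{23}$, $b_2=X_{31}$, $b_3=X_{12}$,
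\begin{equation}\label{eq:det}
\det X=x_1x_2x_3-\sum_ix_i|b_i|^2+2\re\bigl((b_1b_2)b_3\bigr).
\end{equation}
In $\mathsf D(\K)$ the gradient $X^\#$ is the adjugate of $X$, and in $\mathsf D_\C(\K)$ it is the complex conjugate of the adjugate. In both cases the adjoint identity gives $X^{\#\#}=(\det X)X$, so that $\ip{X,X^\#,X^\#}=2\ip{X,X^{\#\#}}=2|X|^2f(X)$. By \eqref{eq:det}, the diagonal matrix units form a full frame. Here $\dim V_i^-=d$, while $\dim V_i^+$ is $0$ for $\mathsf D(\K)$ and $d$ for $\mathsf D_\C(\K)$.
\end{example}

\begin{example}\label{ex:T}
In $\mathsf T(\K)$ the product of $X$ and $X'$ is the trace-free part of $XX'+X'X$. The matrices
\[
\tfrac12\operatorname{diag}(1,1,-1,-1),\qquad\tfrac12\operatorname{diag}(1,-1,1,-1),\qquad\tfrac12\operatorname{diag}(1,-1,-1,1)
\]
form a frame. On its span $f=x_1x_2x_3$, which satisfies \eqref{eq:H}. Every element is diagonalized by an automorphism, so \eqref{eq:H} holds everywhere. The six positions above the diagonal give the six spaces $V_i^\pm$, each of dimension $d$.
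\end{example}

\begin{example}\label{ex:G}
In $\mathsf G$ we have $x^\#=(x_2\times x_3,x_3\times x_1,x_1\times x_2)$, so
\[
|\nabla f|^2=\sum_{a<b}\bigl(|x_a|^2|x_b|^2-\ip{x_a,x_b}^2\bigr).
\]
The derivative of $\ip{x_a,x_b}$ along $\nabla f$ is $2f$ if $a=b$ and $0$ otherwise. Hence $\Delta_\infty f=2|x|^2f$. Let $e_1,e_2\in\R^7$ be orthonormal and $e_3=e_1\times e_2$. Then $(e_1,0,0)$, $(0,e_2,0)$, $(0,0,e_3)$ is a frame. It is full, because $(0,e_3,0)\in V_1$, and similarly for $V_2$ and $V_3$.
\end{example}

\subsection{Algebras without 2-nilpotents}
To find a $2$-nilpotent, we examine the critical points of $|\nabla f|^2$ on the sphere.

\begin{lemma}\label{lem:nonil}
If $\A$ has no nonzero $2$-nilpotent, then $|\nabla f|^2=\frac13|x|^4$.
\end{lemma}
\begin{proof}
Let $x$ be a critical point of $|x^\#|^2$ on the unit sphere. Then $xx^\#=\lambda x$ with $\lambda=2|x^\#|^2$, and it suffices to prove that $\lambda=\frac23$. By \eqref{eq:H}, $3\lambda f(x)=2f(x)$, so we may assume $f(x)=0$. Then \eqref{eq:G} gives $x^{\#\#}=cx^\#$ with $c=1-2\lambda$. By hypothesis $x^\#\neq0$ and $c\neq0$, so $e=x^\#/(2c)$ lies in $\Idm(\A)$. The equality $|e|^2=\frac34$ reads $\lambda=6(1-2\lambda)^2$, whence $\lambda\in\{\frac23,\frac38\}$. If $\lambda=\frac38$, then $ex=\frac34x$, contrary to Lemma~\ref{lem:identities}.
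\end{proof}

\section{The Peirce decomposition of a 2-nilpotent}\label{sec:nil}

\subsection{The idea of the proof}
The multiplication operator of a unit $2$-nilpotent has eigenvalues in $\{0,\pm1\}$. Its eigenspaces obey very restrictive fusion rules and a norm identity (Lemma~\ref{lem:fusion}). These imply that $\A$ is of Clifford type or contains a frame. Imposing the rules for all three members of a frame reduces the product to four tensors. One is a composition of quadratic forms, as in a cubic Jordan algebra. The second lies in the centroid of this composition. Since the centroid is commutative, this tensor amounts to at most one complex structure. The third turns the composition into a multiplication of anticommuting operators, and it can be nonzero only in dimension $21$. The fourth vanishes whenever the frame is full.

\subsection{Fusion rules and the norm identity}
Let $w$ be a unit $2$-nilpotent and $L=L(w)$. By \eqref{eq:G2}, $L^3=L$. Hence
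\begin{equation}\label{eq:nilpeirce}
\A=\R w\oplus N\oplus E^+\oplus E^-,\qquad N=\ker L\cap w^\perp,\quad E^\pm=\ker(L\mp\id).
\end{equation}
Put $E=E^+\oplus E^-$, and let subscripts denote orthogonal projections. For $a,b\in N\oplus E$ define
\begin{equation}\label{eq:bracket}
[a,b]=2\ip{a_N,b_N}+\ip{a_E,b_E}.
\end{equation}

\begin{lemma}\label{lem:fusion}
Let $\nu,\nu'\in N$ and $p,p'\in E^\eps$. Then
\begin{gather}
NN\subset E,\qquad E^+E^-\subset N,\qquad E^\eps N\subset N\oplus E^{-\eps},\qquad pp'=\eps\ip{p,p'}w,\label{eq:fusion}\\
\ip{L\nu^\#,\nu^\#}=0,\label{eq:null}\\
[p\nu,p\nu]=|p|^2|\nu|^2,\label{eq:norm}\\
[p\nu,p'\nu']+[p\nu',p'\nu]=2\ip{p,p'}\ip{\nu,\nu'}.\label{eq:normpol}
\end{gather}
\end{lemma}
\begin{proof}
Let $x=tw+y$ with $y\perp w$. Then $x^\#=tLy+y^\#$ and $f(x)=\frac t2\ip{Ly,y}+f(y)$. The coefficients of $t^2$ and $t$ in \eqref{eq:H} give
\begin{align}
\ip{L^2y,y,y}+\ip{y,Ly,Ly}&=\tfrac13\ip{y,y,y},\label{eq:t2}\\
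\ip{Ly^\#,y^\#}+2\ip{y(Ly),y^\#}&=|y|^2\ip{Ly,y}.\label{eq:t1}
\end{align}
Polarize \eqref{eq:t2} and evaluate it on eigenvectors $y_1,y_2,y_3\in w^\perp$ with eigenvalues $a,b,c$:
\[
(a^2+b^2+c^2+ab+bc+ca-1)\ip{y_1,y_2,y_3}=0 .
\]
For $a,b,c\in\{0,\pm1\}$, the first factor vanishes only for the permutations of $(0,0,\pm1)$ and $(0,1,-1)$. Together with $\ip{y_1y_2,w}=\ip{Ly_1,y_2}$, this proves \eqref{eq:fusion}.

Now take $y=\nu+p$. By \eqref{eq:fusion},
\[
y^\#=\nu^\#+p\nu+\tfrac\eps2|p|^2w,\qquad y(Ly)=\eps\,p\nu+|p|^2w .
\]
The terms of \eqref{eq:t1} of degree $0$ in $p$ give \eqref{eq:null}. The terms of degree $2$ give $-\eps|(p\nu)_E|^2+2\eps|p\nu|^2=\eps|\nu|^2|p|^2$, which is \eqref{eq:norm}. Finally, \eqref{eq:normpol} is the polarization of \eqref{eq:norm}.
\end{proof}

\subsection{A dichotomy}
The next step depends on whether the product vanishes on $N$.

\begin{lemma}\label{lem:dichotomy}
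If $NN=0$, then $\A$ is of Clifford type. If $NN\neq0$, then $w$ belongs to a frame.
\end{lemma}
\begin{proof}
Suppose $NN=0$, and put $Z=\R w\oplus N$ and $Y=E$. By \eqref{eq:fusion}, $f(z+y)=\frac12\ip{zy,y}$, so $Y\neq0$. For $\nu\in N$ the operator $L(\nu)$ maps $E^\pm$ into $E^\mp$. Thus it anticommutes with $L$ on $Y$, and by \eqref{eq:norm} its square on $Y$ is $|\nu|^2\id$. Hence $A(z)=L(z)|_Y$ satisfies $A(z)^2=|z|^2\id$.

Suppose $NN\neq0$. Replacing $w$ by $-w$ if necessary, we find a unit vector $p\in E^+$ for which the self-adjoint operator $S:\nu\mapsto(p\nu)_N$ on $N$ is nonzero. On the invariant subspace $N\oplus E^-$ we have, by \eqref{eq:fusion} and \eqref{eq:norm},
\[
L(p)=\begin{pmatrix}S&T^*\\T&0\end{pmatrix},\qquad 2S^2+T^*T=\id .
\]
Since $p^\#=\frac12w$, $pp^\#=\frac12p$ and $f(p)=0$, the identity \eqref{eq:G2} gives $L(p)^3\nu=\frac12(\id-L)(p\nu)$ for $\nu\in N$. Projecting to $N$, we get
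\[
\tfrac12S=S^3+ST^*T+T^*TS=2S-3S^3 .
\]
So the nonzero eigenvalues of $S$ are $\pm1/\sqrt2$. After changing the sign of $p$ if necessary, there is a unit vector $\nu\in N$ with $S\nu=\nu/\sqrt2$.

For any unit vector $p'$ in $E^+$ or in $E^-$, \eqref{eq:norm} gives
\[
\ip{\nu^\#,p'}=\tfrac12\ip{p'\nu,\nu}\leq\tfrac1{2\sqrt2},
\]
and equality implies $p'\nu=\nu/\sqrt2$. Equality holds for $p'=p$, so the $E^+$-component of $\nu^\#$ is $p/(2\sqrt2)$. By \eqref{eq:null}, the $E^-$-component is $p'/(2\sqrt2)$ for some unit vector $p'\in E^-$, and equality holds for this $p'$ as well. Put
\[
w_1=w,\qquad w_2=\frac{p+p'}{\sqrt2},\qquad w_3=\frac{p-p'}{\sqrt2}.
\]
Then $\nu^\#=\frac12w_2$, $\nu\nu^\#=\frac12\nu$ and $f(\nu)=0$. So \eqref{eq:G} at $\nu$ reads $\nu^\#+\nu^{\#\#}=\nu^\#$, and hence $w_2^2=0$. Since $p^2=w=-(p')^2$, this means $pp'=0$. It follows that $w_3^2=0$ and $w_2w_3=w_1$. Finally, $w_1w_2=w_3$ and $w_1w_3=w_2$ by construction.
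\end{proof}

\section{Frames}\label{sec:frames}

In this section $w_1,w_2,w_3$ is a frame, and $N_i$, $E_i^\pm$, $E_i$ are the spaces \eqref{eq:nilpeirce} for $w=w_i$. An element of $V_i^+$ or $V_i^-$ is called \emph{homogeneous}, and $v_i$ always denotes an element of $V_i$.

\subsection{The decomposition}\label{ssec:dec}
We first determine how the frame acts on $W^\perp$.

\begin{lemma}\label{lem:dec}
There is an orthogonal decomposition
\[
\A=W\oplus V_1\oplus V_2\oplus V_3\oplus M_1\oplus M_2\oplus M_3,\qquad V_i=V_i^+\oplus V_i^- .
\]
Moreover, there are a Euclidean space $M$ and bijective isometries $M\to M_i$, $m\mapsto m_i$, such that
\begin{equation}\label{eq:wm}
w_im_i=0,\qquad w_im_j=-m_k .
\end{equation}
Consequently
\begin{equation}\label{eq:NE}
\begin{aligned}
N_i&=M_i\oplus V_j\oplus V_k,\\
E_i^\eps&=\R(w_j+\eps w_k)\oplus V_i^\eps\oplus\{m_j-\eps m_k:\ m\in M\}.
\end{aligned}
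\end{equation}
\end{lemma}
\begin{proof}
Restrict the $L_i$ to the invariant subspace $W^\perp$, and put $P_i=L_i^2$. This is the projection onto $E_i\cap W^\perp$. We have $w_j+\eps w_k\in E_i^\eps$, so by \eqref{eq:fusion} this element annihilates $E_i^\eps\cap W^\perp$. In other words,
\begin{equation}\label{eq:LP}
L_jP_i=-L_kL_i .
\end{equation}
Applying \eqref{eq:LP} twice gives
\begin{equation}\label{eq:PP}
P_jP_i=-L_jL_kL_i=L_iP_kL_i .
\end{equation}
The right side is self-adjoint, so the $P_i$ commute.

For $x=\sum x_iw_i$ we have $x^\#=\sum x_jx_kw_i$ and $xx^\#=\sum x_i(x_j^2+x_k^2)w_i$. The coefficient of $x_1x_2x_3$ in \eqref{eq:G2} therefore gives
\[
\sum_{(i,j,k)}L_iL_jL_k+2\sum_iP_i=2\id .
\]
By \eqref{eq:PP}, this says $\sum_iP_i-\sum_{i<j}P_iP_j=\id$. Thus on each nonzero joint eigenspace exactly one or exactly two of the $P_i$ equal $1$. The eigenspace on which only $P_i$ equals $1$ is $V_i$. Let $M_i$ be the eigenspace on which only $P_i$ vanishes.

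For $v\in V_i$, \eqref{eq:LP} gives $L_kL_iv=-L_jv=0$, and likewise $L_jL_iv=0$. So the orthogonal involution $L_i$ of $V_i\oplus M_j\oplus M_k$ preserves $V_i$ and $M_j\oplus M_k$. For $y\in M_j$ we have $L_kL_iy=-L_jy=0$, so $L_i$ interchanges $M_j$ and $M_k$. By \eqref{eq:PP}, $(-L_j)(-L_k)(-L_i)$ is the identity on $M_k$. Hence the isometries $-L_i:M_j\to M_k$ identify the three spaces consistently with a single space $M$. This gives \eqref{eq:wm}, and \eqref{eq:NE} follows.
\end{proof}

\subsection{The multiplication}\label{ssec:mult}
For $m,m',m''\in M$ and $v,v'\in V_i$, define operators $K_i(m)$ on $V_i$ and $\Omega_{ij}(v)$ on $M$, and a trilinear form $\phi$ on $M$, by
\begin{gather*}
\ip{K_i(m)v,v'}=\ip{m_i,v,v'},\qquad\ip{\Omega_{ij}(v)m,m'}=\ip{v,m_i,m_j'},\\
\phi(m,m',m'')=\ip{m_1,m_2',m_3''}.
\end{gather*}

\begin{lemma}\label{lem:mult}
Among the triples formed from the six spaces $V_i$, $M_i$, the form $\ip{\cdot,\cdot,\cdot}$ can be nonzero only on
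\begin{equation}\label{eq:types}
V_1V_2V_3,\qquad M_iV_iV_i,\qquad V_iM_iM_j,\qquad M_1M_2M_3 .
\end{equation}
The operator $K_i(m)$ anticommutes with $L_i$, the operator $\Omega_{ij}(v)$ is skew-adjoint, $\phi$ is alternating, and
\begin{equation}\label{eq:Omegasign}
\Omega_{ik}(v)=\eps\,\Omega_{ij}(v)\qquad\text{for }v\in V_i^\eps .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:fusion}, the form vanishes on a triple unless, for each $i$, one or two of the three spaces lie in $E_i$. The space $V_i$ lies only in $E_i$, while $M_i$ lies only in $E_j$ and $E_k$. This leaves the triples \eqref{eq:types}, together with $M_iV_iV_j$ and $V_iM_iM_i$.

Next we use the inclusions $E_a^\eps E_a^\eps\subset\R w_a$, $a=1,2,3$, with \eqref{eq:NE}. For $v_j\in V_j^\eps$,
\[
0=\ip{v_i,v_j,m_i-\eps m_k}=\ip{v_i,v_j,m_i},
\]
which removes $M_iV_iV_j$. Similarly,
\[
0=\ip{v_i,m_i\pm m_j,m_i\pm m_j}=\ip{v_i,m_i,m_i}\pm2\ip{v_i,m_i,m_j}.
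\]
This removes $V_iM_iM_i$ and shows that $\Omega_{ij}(v_i)$ is skew-adjoint. The relation $\ip{m_k',m_i+m_j,m_i+m_j}=0$ shows that $\phi$ is alternating. Finally, let $v,v'\in V_i^\eps$. Then $\ip{m_i,v,v'}=0$, so $K_i(m)$ anticommutes with $L_i$, and $\ip{m_i,v,m_j'-\eps m_k'}=0$, which is \eqref{eq:Omegasign}.
\end{proof}

The components of products along $W$ are given by $\ip{ab,w_i}=\ip{L_ia,b}$. Lemmas~\ref{lem:dec} and \ref{lem:mult} therefore yield
\begin{equation}\label{eq:products}
\begin{aligned}
&V_iV_j\subset V_k,\qquad M_iM_i=0,\qquad m_im_j'\in-\ip{m,m'}w_k+M_k+V_i+V_j,\\
&v_im_i=K_i(m)v_i+(\Omega_{ij}(v_i)m)_j+(\Omega_{ik}(v_i)m)_k,\\
&v_im_j=-(\Omega_{ij}(v_i)m)_i .
\end{aligned}
\end{equation}
We put
\[
I_i(m)=L_iK_i(m),\qquad \Omega(v_i)=\Omega_{ij}(v_i)\quad\text{for $(i,j,k)$ cyclic}.
\]
The operator $I_i(m)$ on $V_i$ is skew-adjoint and anticommutes with $L_i$. We also put
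\[
a_i^\eps(m,m')=\sum_v\ip{\Omega(v)m,m'}^2,
\]
where $v$ runs over an orthonormal basis of $V_i^\eps$.

\subsection{The structure equations}
Each of the following relations is a special case of the norm identity.

\begin{lemma}[Structure equations]\label{lem:structure}
Let $m,m'\in M$.
\begin{itemize}
\item[(i)] $V_i^\eps V_j^\delta\subset V_k^{-\eps\delta}$. If $v_i$ is homogeneous, then $2|v_iv_j|^2=|v_i|^2|v_j|^2$ for all $v_j\in V_j$.
\item[(ii)] If $v_i$ is homogeneous, then $|I_i(m)v_i|^2+2|\Omega(v_i)m|^2=|v_i|^2|m|^2$.
\item[(iii)] $\ip{I_1(m)v_1,v_2,v_3}=\ip{v_1,I_2(m)v_2,v_3}=\ip{v_1,v_2,I_3(m)v_3}$.
\item[(iv)] If $(i,j,k)$ is cyclic, then $\Omega(v_i)\Omega(v_j)=-\Omega(v_j)\Omega(v_i)=-\Omega(v_iv_j)$.
\item[(v)] $a_i^+=a_i^-$, and
\[
|\phi(m,m',\cdot)|^2+2\sum_ia_i^+(m,m')=|m|^2|m'|^2-\ip{m,m'}^2 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
We apply \eqref{eq:norm} and \eqref{eq:normpol} with $w=w_i$, and compute products by \eqref{eq:products}. By \eqref{eq:NE}, the bracket $[\cdot,\cdot]$ has weight $2$ on $M_i,V_j,V_k$ and weight $1$ on $\R w_j,\R w_k,V_i,M_j,M_k$. By linearity we may take $v_i\in V_i^\eps$ throughout. Put $\hat m=m_j-\eps m_k\in E_i^\eps$.

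(i) The norm formula is \eqref{eq:norm} for $(p,\nu)=(v_i,v_j)$. For $v_j\in V_j^\delta$ and $v_k\in V_k^\gamma$, take $(p,p',\nu,\nu')=(w_j+\eps w_k,v_i,v_j,v_k)$ in \eqref{eq:normpol}. This gives $(\delta+\eps\gamma)\ip{v_i,v_j,v_k}=0$, which proves the inclusion.

(ii) This is \eqref{eq:norm} for $(p,\nu)=(v_i,m_i)$, combined with \eqref{eq:Omegasign}.

(iii) Take $(p,p',\nu,\nu')=(v_i,\hat m,v_j,v_k)$. The $V_k$-component of $\hat mv_k$ is $-\eps K_k(m)v_k$, and the $V_j$-component of $\hat mv_j$ is $K_j(m)v_j$. Hence
\[
\ip{v_i,K_j(m)v_j,v_k}=\eps\ip{v_i,v_j,K_k(m)v_k}=-\ip{v_i,L_jv_j,I_k(m)v_k},
\]
where the second equality uses the inclusion in (i). Now replace $v_j$ by $L_jv_j$ and use $K_j(m)L_j=-I_j(m)$.

(iv) Take $(p,p',\nu,\nu')=(v_i,\hat m,m_i',v_j)$. We have
\begin{align*}
v_im_i'&=K_i(m')v_i+(\Omega_{ij}(v_i)m')_j+\eps(\Omega_{ij}(v_i)m')_k,\\
\hat mv_j&=K_j(m)v_j+(\Omega_{ji}(v_j)m)_i+\eps(\Omega_{jk}(v_j)m)_j+(\Omega_{jk}(v_j)m)_k .
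\end{align*}
Therefore
\[
[v_im_i',\hat mv_j]=2\eps\ip{\Omega_{ij}(v_i)m',\Omega_{jk}(v_j)m}=-2\eps\ip{\Omega(v_i)\Omega(v_j)m,m'}.
\]
Since $v_iv_j\in V_k$, the other term of \eqref{eq:normpol} is
\[
[v_iv_j,\hat mm_i']=-2\eps\ip{v_iv_j,m_k,m_i'}=-2\eps\ip{\Omega(v_iv_j)m,m'}.
\]
The two terms add up to zero, so $\Omega(v_i)\Omega(v_j)=-\Omega(v_iv_j)$. Taking adjoints gives the remaining equality.

(v) Take $(p,\nu)=(\hat m,m_i')$ in \eqref{eq:norm}. The components of $\hat mm_i'$ in $W$, $M_j\oplus M_k$, $V_i$, $V_j$, $V_k$ have the squared norms
\[
2\ip{m,m'}^2,\qquad2|\phi(m,m',\cdot)|^2,\qquad4a_i^{-\eps},\qquad a_j^++a_j^-,\qquad a_k^++a_k^- .
\]
For the third, note that $\ip{v,m_i',\hat m}=(1-\eps\delta)\ip{\Omega_{ij}(v)m',m}$ for $v\in V_i^\delta$, by \eqref{eq:Omegasign}. Since $|\hat m|^2=2|m|^2$, we obtain
\[
\ip{m,m'}^2+|\phi(m,m',\cdot)|^2+2a_i^{-\eps}+a_j^++a_j^-+a_k^++a_k^-=|m|^2|m'|^2 .
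\]
This holds for both signs $\eps$ and every $i$, which gives (v).
\end{proof}

\begin{lemma}\label{lem:full}
A frame of $\A$ is full if and only if $\A$ is not of Clifford type.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:structure}(i), if two of the spaces $V_i$ are nonzero, so is the third. Hence a frame that is not full has $V_j=V_k=0$ for some $j\neq k$. Then $N_iN_i=M_iM_i=0$, and $\A$ is of Clifford type by Lemma~\ref{lem:dichotomy}.

Conversely, let $\A=Z\oplus Y$ be as in Example~\ref{ex:clifford}. A $2$-nilpotent $(z,y)$ satisfies $A(z)y=0$, so it lies in $Z$ or in $Y$. Since $YY\subset Z$, some member of the frame, say $w_1$, lies in $Z$. Then $V_2\subset N_1\subset Z$, so $V_2V_2=0$. But $v^2=\pm|v|^2w_2$ for $v\in V_2^\pm$, and hence $V_2=0$.
\end{proof}

\section{Algebras with a full frame}\label{sec:full}

In Subsections~\ref{ssec:centroid} and \ref{ssec:cases} the frame is full. Changing the signs of two members of a frame gives another frame, so we may assume that $V_1^-$ and $V_2^-$ are nonzero. By Lemma~\ref{lem:structure}(i), $V_3^-$ is then nonzero too, and $V_1,V_2,V_3$ have the same dimension.

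\subsection{The centroid}\label{ssec:centroid}
Lemma~\ref{lem:structure}(iii) says that the triples $(I_1(m),I_2(m),I_3(m))$ belong to the centroid of the trilinear form on $V_1\times V_2\times V_3$. We use the familiar fact that such a centroid is commutative.

\begin{lemma}\label{lem:centroid}
There is a vector $m^0\in M$ with $|m^0|\in\{0,1\}$ and with the following properties.
\begin{itemize}
\item[(i)] If $m^0=0$, then all $I_i(m)$ vanish. Otherwise $I_i(m)=\ip{m,m^0}J_i$, where $J_i$ is an orthogonal complex structure on $V_i$.
\item[(ii)] For every homogeneous unit vector $v\in V_i$, the operator $-2\Omega(v)^2$ is the orthogonal projection of $M$ onto $M'=(m^0)^\perp$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $I_i=I_i(m)$ and $I_i'=I_i(m')$. By Lemma~\ref{lem:structure}(iii),
\begin{align*}
\ip{I_iI_i'v_i,v_j,v_k}&=\ip{I_i'v_i,I_jv_j,v_k}=\ip{v_i,I_jv_j,I_k'v_k}\\
&=\ip{I_iv_i,v_j,I_k'v_k}=\ip{I_i'I_iv_i,v_j,v_k}.
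\end{align*}
Multiplication by a nonzero homogeneous $v_j$ is injective on $V_i$, so $I_i$ and $I_i'$ commute. Thus $R_i=I_iI_i'$ is self-adjoint. It commutes with $L_i$, and so it has a basis of homogeneous eigenvectors. Lemma~\ref{lem:structure}(iii) also gives $(R_iv_i)v_j=v_i(R_jv_j)$. Products of nonzero homogeneous vectors $v_i,v_j$ are nonzero, so every eigenvalue of $R_i$ equals every eigenvalue of $R_j$. Hence
\[
I_i(m)I_i(m')=-\beta(m,m')\id,\qquad i=1,2,3,
\]
for a symmetric bilinear form $\beta$ on $M$. It is positive semidefinite because the $I_i(m)$ are skew-adjoint.

If $\beta=0$, then all $I_i(m)$ vanish, and we put $m^0=0$. Otherwise choose $m'$ with $\beta(m',m')=1$, put $J_i=I_i(m')$, and define $m^0$ by $\ip{m,m^0}=\beta(m,m')$. Then $J_i^2=-\id$ and $I_i(m)=\ip{m,m^0}J_i$.

In either case, let $\Pi m=m-\ip{m,m^0}m^0$. Lemma~\ref{lem:structure}(ii) now reads $-2\Omega(v)^2=|v|^2\Pi$ for homogeneous $v$. Take homogeneous unit vectors $v_1,v_2$. Then $v_1v_2$ is homogeneous with $|v_1v_2|^2=\frac12$, and Lemma~\ref{lem:structure}(iv) gives
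\[
-\tfrac14\Pi=\Omega(v_1v_2)^2=-\Omega(v_1)^2\Omega(v_2)^2=-\tfrac14\Pi^2 .
\]
So $\Pi^2=\Pi$. This forces $|m^0|\in\{0,1\}$, and $\Pi$ is the projection onto $M'$.
\end{proof}

\subsection{The three cases}\label{ssec:cases}
Either $M=0$, or $M\neq0$ and $M'=0$, or $M'\neq0$. We treat these cases in turn.

\begin{lemma}\label{lem:caseA}
Let $M=0$. If $V_3^+=0$, then $\A\cong\mathsf D(\K)$ for some $\K$. Otherwise $\A\cong\mathsf T(\K)$ for some $\K\neq\mathbb O$.
\end{lemma}
\begin{proof}
On each $V_i$ consider the nondegenerate quadratic form $Q(v)=-\ip{L_iv,v}$, and write $v_1*v_2=\sqrt2\,v_1v_2$. For $\nu=v_1+v_2\in N_3$ we have $\nu^\#=-\frac12Q(v_1)w_1-\frac12Q(v_2)w_2+v_1v_2$. So \eqref{eq:null} for $w=w_3$ gives
\begin{equation}\label{eq:comp}
Q(v_1*v_2)=Q(v_1)Q(v_2).
\end{equation}
Fix unit vectors $s_1\in V_1^-$ and $s_2\in V_2^-$. By Lemma~\ref{lem:structure}(i), the maps
\[
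v_1\mapsto c_1=v_1*s_2,\qquad v_2\mapsto c_2=s_1*v_2
\]
are isometries onto $V_3$ which carry $L_1$ and $L_2$, respectively, to $L_3$. Define a product on $V_3$ by $c_1\circ c_2=v_1*v_2$. It has the unit $s_1*s_2$, and by \eqref{eq:comp}, $B=(V_3,\circ,Q)$ is a composition algebra. By Lemma~\ref{lem:structure}(i), $\sigma=-L_3$ is an involutive automorphism of $B$. With $c_3=v_3$ we have
\begin{equation}\label{eq:coord}
f\Bigl(\sum_i(x_iw_i+v_i)\Bigr)=x_1x_2x_3-\frac12\sum_ix_iQ(c_i)+\frac1{\sqrt2}\ip{c_1\circ c_2,c_3}.
\end{equation}
The inner product of $B$ is $Q(\cdot,\sigma\,\cdot)$, where $Q$ also denotes the bilinear form with $Q(c,c)=Q(c)$. So the pair $(B,\sigma)$ determines $\A$.

If $V_3^+=0$, then $Q$ is positive definite, and $B\cong\K$ by Hurwitz's theorem. The substitution $(c_1,c_2,c_3)=\sqrt2\,(b_1,b_2,\bar b_3)$ turns \eqref{eq:coord} into \eqref{eq:det}.

If $V_3^+\neq0$, then the fixed algebra $V_3^-$ of $\sigma$ is a proper positive definite composition subalgebra $\K$ of $B$. Choose $\ell\in V_3^+$ with $Q(\ell)=-1$. Multiplication by $\ell$ is bijective and interchanges $V_3^+$ and $V_3^-$, so $B=\K\oplus\K\circ\ell$. By the doubling theorem \cite[Section~1.5]{SV00}, $\K$ is associative and the product of $B$ is given by the Cayley--Dickson formula. Hence $(B,\sigma)$, and with it $\A$, is determined by $d=\dim\K\in\{1,2,4\}$. By Example~\ref{ex:T}, the algebra $\mathsf T(\K)$ has a full frame with $M=0$ and $\dim V_i^\pm=d$. Therefore $\A\cong\mathsf T(\K)$.
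\end{proof}

\begin{lemma}\label{lem:caseB}
If $M\neq0$ and $M'=0$, then $\A\cong\mathsf D_\C(\K)$ for some $\K$.
\end{lemma}
\begin{proof}
Here $M=\R m^0$ with $|m^0|=1$. So $\phi=0$, and $\Omega=0$ by Lemma~\ref{lem:centroid}(ii). By \eqref{eq:fusion} and Lemma~\ref{lem:structure}(i), $\A_0=W\oplus V_1^-\oplus V_2^-\oplus V_3^-$ is a subalgebra, and $\A_0\cong\mathsf D(\K)$ by Lemma~\ref{lem:caseA}. Since $J_i$ interchanges $V_i^+$ and $V_i^-$, we can identify $\A$ isometrically with $\A_0\otimes\C$ by setting $\mathbf iw_i=m^0_i$ and $\mathbf iv=J_iv$ for $v\in V_i^-$.

Let $x=\sum_i(\xi_iw_i+\eta_im_i^0+v_i)$ and $\zeta_i=\xi_i+\mathbf i\eta_i$. Since $K_i(m^0)=L_iJ_i$,
\[
f(x)=\Bigl(\xi_1\xi_2\xi_3-\sum_i\xi_i\eta_j\eta_k\Bigr)+\frac12\sum_i\ip{(\xi_iL_i+\eta_iL_iJ_i)v_i,v_i}+\ip{v_1,v_2,v_3}.
\]
The first bracket is $\re(\zeta_1\zeta_2\zeta_3)$. For $v_i=a+J_ib$ with $a,b\in V_i^-$,
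\[
\ip{(\xi_iL_i+\eta_iL_iJ_i)v_i,v_i}=-\re\Bigl(\zeta_i\bigl(|a|^2-|b|^2+2\mathbf i\ip{a,b}\bigr)\Bigr).
\]
For $v_i\in V_i^-$ and $r_i\in\{0,1\}$, Lemma~\ref{lem:structure}(iii) and (i) give
\[
\ip{J_1^{r_1}v_1,J_2^{r_2}v_2,J_3^{r_3}v_3}=\ip{J_1^{r_1+r_2+r_3}v_1,v_2,v_3}=\re(\mathbf i^{\,r_1+r_2+r_3})\ip{v_1,v_2,v_3}.
\]
Thus $f$ is the real part of the complex extension of $f|_{\A_0}=\det$.
\end{proof}

\begin{lemma}\label{lem:caseC}
If $M'\neq0$, then $\A\cong\mathsf G$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:centroid}(ii), for each homogeneous unit vector $v$ the operator $\sqrt2\,\Omega(v)$ annihilates $m^0$ and is an orthogonal complex structure on $M'$.

First we show that $\dim V_i^\eps\leq1$. Let $(i,j,k)$ be cyclic, suppose that $v,v'\in V_i^\eps$ are orthonormal, and choose a homogeneous unit vector $v_j$. Polarizing Lemma~\ref{lem:centroid}(ii) shows that $\Omega(v')$ anticommutes with $\Omega(v)$. By Lemma~\ref{lem:structure}(iv) it anticommutes with $\Omega(v_j)$, so it commutes with $\Omega(v)\Omega(v_j)=-\Omega(vv_j)$. But $vv_j\in V_k$, so by the same lemma $\Omega(v')$ anticommutes with $\Omega(vv_j)$. This is impossible, since both operators are invertible on $M'\neq0$.

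Since $V_i\neq0$ and $a_i^+=a_i^-$, both $V_i^+$ and $V_i^-$ are lines. If $v_i^\pm$ are unit vectors spanning them, then $a_i^+=a_i^-$ says that $\Omega(v_i^+)=\pm\Omega(v_i^-)$. Choose the signs of these vectors so that
\[
\sqrt2\,\Omega(v_i^+)=\sqrt2\,\Omega(v_i^-)=:\omega_i .
\]
By Lemma~\ref{lem:structure}(i) and (iv), the $\omega_i$ anticommute and $\omega_1\omega_2=\pm\omega_3$. Changing the signs of both $v_3^\pm$ if necessary, we get $\omega_1\omega_2=\omega_3$. So $M'$ is a quaternionic vector space, and Lemma~\ref{lem:structure}(iv) forces
\begin{equation}\label{eq:vvv}
v_1^\eps v_2^\delta=-\tfrac1{\sqrt2}\,v_3^{-\eps\delta}\qquad\text{for all }\eps,\delta .
\end{equation}
Lemma~\ref{lem:structure}(v) now takes the form
\begin{equation}\label{eq:quat}
|\phi(m,m',\cdot)|^2+\ip{m,m'}^2+\sum_i\ip{\omega_im,m'}^2=|m|^2|m'|^2,\qquad m,m'\in M .
\end{equation}

Next we show that $\phi=0$. For $m\in M'$ and $m'=\omega_im$, \eqref{eq:quat} gives $\phi(m,\omega_im,\cdot)=0$. By polarization, $\phi(\omega_im,m',\cdot)=\phi(m,\omega_im',\cdot)$ for all $m,m'\in M'$. Hence
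\[
\phi(\omega_3m,m',\cdot)=\phi(\omega_1\omega_2m,m',\cdot)=\phi(m,\omega_2\omega_1m',\cdot)=-\phi(\omega_3m,m',\cdot).
\]
So $\phi$ vanishes on $M'\times M'\times M$. As $\phi$ is alternating and $M'$ has codimension at most $1$, we get $\phi=0$.

Fix a unit vector $m\in M'$. By \eqref{eq:quat}, the vectors $m,\omega_1m,\omega_2m,\omega_3m$ form an orthonormal basis of all of $M$. Thus $M=M'$ has dimension $4$, $m^0=0$ and $K_i=0$. The images of these four vectors in the $M_i$, the $w_i$ and the $v_i^\pm$ form an orthonormal basis of $\A$. In this basis all structure constants are fixed by Lemmas~\ref{lem:dec} and \ref{lem:mult}, by \eqref{eq:vvv} and by the quaternion relations. So there is at most one algebra with $M'\neq0$, and its dimension is $3+6+12=21$.

By Example~\ref{ex:G}, $\mathsf G$ has a full frame. Its dimension $21$ does not occur in Lemmas~\ref{lem:caseA} and \ref{lem:caseB}, so it has $M'\neq0$. Hence $\A\cong\mathsf G$.
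\end{proof}

\subsection{Proofs of Theorems~\ref{mthm:A} and \ref{mthm:B}}
We first justify the last column of Table~\ref{tab:forms}. For $\mathsf C(\K)$ and $\mathsf T(\K)$, the linear form $\Delta f$ is invariant under a group acting irreducibly, so it vanishes. The form of $\mathsf D_\C(\K)$ is the real part of a holomorphic function, and that of $\mathsf G$ is linear in each $x_i$. For $\mathsf D(\K)$, \eqref{eq:det} gives $\Delta f=-d\tr X\not\equiv0$.

\begin{proof}[Proof of Theorem~\ref{mthm:A}]
The listed forms are solutions by Subsection~\ref{ssec:examples}. Conversely, let $f\neq0$ satisfy \eqref{eq:H}. If $\A$ has no nonzero $2$-nilpotent, then by Lemma~\ref{lem:nonil} and Theorem~\ref{thm:eiconal}, $f$ is equivalent to $t^3-3t|y|^2$ or to a Cartan cubic. Suppose that $\A$ has a nonzero $2$-nilpotent and is not of Clifford type. Then it has a frame by Lemma~\ref{lem:dichotomy}, and this frame is full by Lemma~\ref{lem:full}. By Lemmas~\ref{lem:caseA}--\ref{lem:caseC}, $\A$ is one of $\mathsf D(\K)$, $\mathsf T(\K)$, $\mathsf D_\C(\K)$, $\mathsf G$.

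It remains to separate the cases. The forms $t^3-3t|y|^2$ and the Cartan cubics are the only ones on the list without nonzero $2$-nilpotents. The former are harmonic only for $n=2$, so they differ from the latter. The other twelve forms in Table~\ref{tab:forms} have full frames, so they are not of Clifford type by Lemma~\ref{lem:full}. Any two forms in the table differ in dimension or in harmonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:B}]
The cube of a linear form satisfies \eqref{eq:hsiang} with $\lambda=0$. By Theorem~\ref{thm:harmonic}, the other nonzero solutions are exactly the nonzero harmonic solutions of \eqref{eq:radial}. A form of Clifford type is harmonic if and only if $\tr A(z)\equiv0$, and $t^3-3t|y|^2$ is harmonic if and only if $n=2$. The claim now follows from Theorem~\ref{mthm:A} and Table~\ref{tab:forms}.
\end{proof}

\section{The idempotent manifolds}\label{sec:idm}

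In this section we prove Theorem~\ref{mthm:C}. It is convenient to work with $2\Idm(\A)=\{x\neq0:x^\#=x\}$.

\subsection{Algebras not of Clifford type}
The row of Table~\ref{tab:idm} for $t^3-3t|y|^2$ is computed in \cite[Example~2.4]{FT26}, and the components are orbits of $SO(n-1)$. For $\mathsf C(\K)$ the idempotents form the homogeneous Veronese embedding of $\K P^2$, with the stated Peirce numbers; see \cite{Cartan39} and \cite[Section~4]{FT26}.

The other algebras have a frame. Put $x=w_1+w_2+w_3$, so that $x^\#=x$. The operator $L(x)$ has the eigenvalues $2,-1,-1$ on $W$, the eigenvalues $-2,1,1$ on the span of $m_1,m_2,m_3$ for each $m\neq0$, and the eigenvalue $\pm1$ on $V_i^\pm$. So the idempotent $x/2$ has the Peirce numbers
\begin{equation}\label{eq:peirceframe}
\Bigl(\dim M,\ \ 2+\sum_i\dim V_i^-,\ \ 2\dim M+\sum_i\dim V_i^+\Bigr).
\end{equation}
The nonzero solutions of $x^\#=x$ in $W$ are the four vectors $\sum\eps_iw_i$ with $\eps_1\eps_2\eps_3=1$.

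In $\mathsf D(\K)$ and $\mathsf T(\K)$, a connected group of automorphisms moves every element into $W$, by the spectral theorem. For $\mathsf D(\K)$ we obtain the identity matrix and the orbit $\K P^2$ of $\operatorname{diag}(1,-1,-1)$. For $\mathsf T(\K)$ we obtain the orbit $\K P^3$ of $\frac12\operatorname{diag}(3,-1,-1,-1)$.

In $\mathsf D_\C(\K)$, a nonzero solution of $X^\#=X$ has adjugate $\bar X$, and so $3\det X=|X|^2=3$. Thus the solutions are the $X$ with $X^{-1}=\bar X$ and $\det X=1$. By \cite[Proposition~X.2.3]{FK94}, these are the elements $\exp(\mathbf iH)$ with $H\in\Herm_3^0(\K)$. The Jordan quadratic representation of $\exp(\mathbf iH/2)$ is unitary, preserves $\det$, and maps the identity matrix to $\exp(\mathbf iH)$. So the solutions form the orbit of the identity matrix under the connected group of unitary maps preserving $\det$. These orbits are the standard models of the four symmetric spaces in Table~\ref{tab:idm}.

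In $\mathsf G$, the equation $x^\#=x\neq0$ forces the $x_i$ to be orthogonal with $|x_i|=|x_j||x_k|$, hence orthonormal. The solutions are therefore the triples $(x_1,x_2,x_1\times x_2)$ with $x_1,x_2$ orthonormal. The group $G_2$ acts transitively on these with stabilizer $SU(2)$.

In each case the Peirce numbers follow from \eqref{eq:peirceframe}, applied also to the frame $w_1,-w_2,-w_3$ for $\mathsf D(\K)$. This proves Theorem~\ref{mthm:C} for algebras not of Clifford type.

\subsection{Algebras of Clifford type}
In the notation of Example~\ref{ex:clifford}, a nonzero solution of $(z,y)^\#=(z,y)$ has $y\neq0$ and $A(z)y=y$. Then $|z|=1$. For $z'\perp z$ the vector $A(z')y$ lies in the $(-1)$-eigenspace of $A(z)$, so $\mu(y)=\frac12|y|^2z$. Hence
\begin{equation}\label{eq:bundle}
2\Idm(\A)=\{(z,y):\ |z|=1,\ A(z)y=y,\ |y|^2=2\}.
\end{equation}
Let $x=(z,y)$ be such a point, and let $z'\perp z$ be a unit vector. The planes with orthonormal bases $z,\,y/\sqrt2$ and $z',\,A(z')y/\sqrt2$ are invariant under $L(x)$, which acts on them by
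\[
\begin{pmatrix}0&\sqrt2\\\sqrt2&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&\sqrt2\\\sqrt2&-1\end{pmatrix}.
\]
The eigenvalues are $2,-1$ and $1,-2$. On the orthogonal complement of all these planes, $L(x)=A(z)$. This gives the Peirce numbers in Table~\ref{tab:idm}. If $q=0$, then \eqref{eq:bundle} consists of two spheres, whose components are orbits of $SO(l_+)\times SO(l_-)$. The next lemma completes the proof of Theorem~\ref{mthm:C}.

\begin{lemma}
Let $q\geq1$. Then $\Idm(\A)$ is connected. The group $\Aut(\A)$, or equivalently its identity component, is transitive on $\Idm(\A)$ if and only if $q\leq3$ or one of the conditions in Theorem~\ref{mthm:C}(iii) holds.
\end{lemma}
\begin{proof}
We use the standard theory of Clifford systems \cite{FKM81}. The number $l$ is a multiple of $\delta(q)$, where $\delta(q)=1,2,4,4,8,8,8,8$ for $q=1,\dots,8$ and $\delta(q+8)=16\delta(q)$. The connected group $\Spin(q+1)$ acts on $\A$ by automorphisms, on $Y$ through the products $A(z)A(z')$ with $|z|=|z'|=1$, and on $Z$ through $SO(Z)$. It contains $(z,y)\mapsto(z,-y)$. So \eqref{eq:bundle} is connected, even when $l=1$.

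Fix a unit vector $z_0\in Z$, and let $Y_+$ be the $(+1)$-eigenspace of $A(z_0)$. Let $C$ be the identity component of the centralizer of $A(Z)$ in $O(Y)$, and put $H=\Spin(q)\cdot C$. Restriction to $Y_+$ identifies $C$ with the identity component of the centralizer of $\Spin(q)$ in $O(Y_+)$. If $H$ is transitive on the unit sphere of $Y_+$, then $\Aut(\A)$ is transitive on \eqref{eq:bundle}.

For $q=1,2,3$ the group $C$ is $SO(l)$, $U(l/2)$, $Sp(l/4)$, respectively, so $H$ is transitive. For $q=4$ we have $C=Sp(k_+)\times Sp(k_-)$, where $4k_\pm$ are the dimensions of the eigenspaces of $A(z_0)\cdots A(z_4)$ on $Y_+$. These eigenspaces are $H$-invariant, so $H$ is transitive if and only if $k_+k_-=0$, that is, $A(z_0)\cdots A(z_4)=\pm\id$.

For $q\geq5$ we use the list of compact connected linear groups that are transitive on a sphere \cite[7.13]{Besse87}: $SO(r)$, $U(r)$, $SU(r)$, $Sp(r)$, $Sp(r)U(1)$, $Sp(r)Sp(1)$ in their standard representations, $G_2$ on $\R^7$, $\Spin(7)$ on $\R^8$ and $\Spin(9)$ on $\R^{16}$. In each of them, a simple normal subgroup of rank at least $2$ is itself transitive. So $H$ is transitive if and only if $\Spin(q)$ is. This requires $Y_+$ to be irreducible, that is, $l=\delta(q)$. For $5\leq q\leq9$ the irreducible spin representations give $Sp(2)$, $SU(4)$, $\Spin(7)$, $SO(8)$, $\Spin(9)$, which are transitive. For $q\geq10$ the only group on the list with Lie algebra $\mathfrak{so}(q)$ acts on $\R^q$, whereas $\delta(q)>q$. Thus $H$ is transitive precisely in the stated cases.

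It remains to show, for $q\geq4$, that transitivity of $\Aut(\A)$ implies transitivity of $H$. If $l=q+1$, then $(q,l)=(7,8)$, and $H$ is transitive. Let $l\neq q+1$. For an automorphism $g$, \eqref{eq:G} gives
\[
2f(gx)\,x+|gx|^2x^\#=2f(x)\,x+|x|^2x^\# .
\]
Since $x$ and $x^\#$ are linearly independent for generic $x$, the map $g$ is an isometry. It also preserves $\tr L(x)^2=2l|z|^2+2(q+1)|y|^2$, and therefore it preserves $Z$ and $Y$. Automorphisms acting trivially on $Z$ centralize $A(Z)$, so the identity component of the stabilizer of $z_0$ is $H$. If $\Aut(\A)$ is transitive on \eqref{eq:bundle}, this stabilizer is transitive on the fiber over $z_0$. The fiber is connected, so $H$ is transitive on it.
\end{proof}

\section{Concluding remarks}\label{sec:final}

\noindent\textbf{Summary.}~
The $2$-nilpotents divide the Euclidean radial $\infty$-Hsiang algebras into three classes. If there are none apart from $0$, the cubic form solves the eiconal equation. If one of them has $NN=0$, the algebra is of Clifford type. Otherwise the algebra has a full frame, with $\dim M\in\{0,1,4\}$, and there are twelve possibilities.

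\medskip\noindent\textbf{Two consequences.}~
By Table~\ref{tab:idm}, an algebra having one idempotent with $n_{-1}\geq1$ and $n_{-1/2}\geq1$ has a harmonic cubic form and a connected idempotent manifold. Secondly, \cite[Theorem~D]{Tk26} states that all known harmonic radial eigencubics are stationary for the ratio $\|p\|_\infty^2/\|p\|_2^2$ of norms on the sphere, taken over harmonic cubics $p$, and it leaves open the case of hypothetical further exceptional eigencubics. By Theorem~\ref{mthm:B} there are none.

\medskip\noindent\textbf{Questions.}
\begin{itemize}
\item[(1)] What are the solutions of \eqref{eq:radial} for an indefinite metric, or over $\C$? Our proof uses positivity in an essential way, in particular in Lemmas~\ref{lem:nonil}, \ref{lem:dichotomy} and \ref{lem:centroid}.
\item[(2)] Theorem~\ref{mthm:B} concerns the radial equation only. A general cubic minimal cone satisfies \eqref{eq:hsiang} with $\lambda|x|^2$ replaced by an arbitrary quadratic form, and Cui \cite{Cui26} has constructed irreducible nonradial examples in dimensions $8$, $14$ and $26$. Can $2$-nilpotents be used to classify the solutions of this more general equation?
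\end{itemize}

\begin{thebibliography}{99}

\bibitem{Besse87} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Cartan39} \'E. Cartan, \emph{Sur des familles remarquables d'hypersurfaces isoparam\'etriques dans les espaces sph\'eriques}, Math. Z. \textbf{45} (1939), 335--367.

\bibitem{Cui26} H. Cui, \emph{Laplacian algebras and subcalibrations for minimal hypercones}, arXiv:2609.17217.

\bibitem{EO00} A. Elduque and S. Okubo, \emph{On algebras satisfying $x^2x^2=N(x)x$}, Math. Z. \textbf{235} (2000), 275--314.

\bibitem{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{FKM81} D. Ferus, H. Karcher and H.~F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

\bibitem{FT24} D.~J.~F. Fox and V.~G. Tkachev, \emph{Algebraic constructions of cubic minimal cones}, arXiv:2410.14267.

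\bibitem{FT26} D.~J.~F. Fox and V.~G. Tkachev, \emph{Idempotent manifolds and quadratic flows of cubic forms with radial infinity-Laplacian}, arXiv:2611.41364.

\bibitem{Hsiang67} W.-Y. Hsiang, \emph{Remarks on closed minimal submanifolds in the standard Riemannian $m$-sphere}, J. Differential Geometry \textbf{1} (1967), 257--267.

\bibitem{MO93} K. Meyberg and J.~M. Osborn, \emph{Pseudo-composition algebras}, Math. Z. \textbf{214} (1993), 67--77.

\bibitem{NTV14} N. Nadirashvili, V.~G. Tkachev and S. Vl\u{a}du\c{t}, \emph{Nonlinear elliptic equations and nonassociative algebras}, Math. Surveys Monogr., vol.~200, Amer. Math. Soc., 2014.

\bibitem{SV00} T.~A. Springer and F.~D. Veldkamp, \emph{Octonions, Jordan algebras and exceptional groups}, Springer, Berlin, 2000.

\bibitem{Tk10a} V.~G. Tkachev, \emph{A generalization of Cartan's theorem on isoparametric cubics}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2889--2895.

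\bibitem{Tk10b} V.~G. Tkachev, \emph{On a classification of minimal cubic cones in $\R^n$}, arXiv:1009.5409.

\bibitem{Tk10c} V.~G. Tkachev, \emph{Minimal cubic cones via Clifford algebras}, Complex Anal. Oper. Theory \textbf{4} (2010), 685--700.

\bibitem{Tk19} V.~G. Tkachev, \emph{V.M. Miklyukov: from dimension 8 to nonassociative algebras}, arXiv:1904.08162.

\bibitem{Tk26} V.~G. Tkachev, \emph{Hsiang cubics as spherical Chebyshev polynomials: equioscillation and idempotent quadrature}, arXiv:2610.13532.

\end{thebibliography}

\end{document}
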